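\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
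\newcommand{\trdeg}{\mathrm{trdeg}}

\begin{document}

\title[Approximation of sections]{Approximation of sections over Berkovich curves and over the Fargues-Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Runge's theorem for arbitrary rationally connected fibrations over a curve over an algebraically closed non-archimedean field of residue characteristic zero: every analytic section near a compact set is a uniform limit of algebraic sections. We deduce that $R$-equivalence is trivial on rationally connected varieties over the local fields $B_{\mathrm{dR}}$ of the Fargues-Fontaine curve. As a consequence, a rationally connected variety with a rational point over the function field of that curve satisfies weak approximation at all closed points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value, and let $B$ be a smooth projective connected curve over $\Omega$. Let
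$$
\cY\to B
$$
be a surjective morphism from a smooth projective variety whose generic fiber $Y$ is rationally connected. By a theorem of T.\ Graber, J.\ Harris and J.\ Starr it has a section (cf.\ \cite{GHS}). Our main theorem says that there are enough sections to approximate all local analytic ones.

\begin{theorem}[cf.\ Theorem \ref{thm:runge}]
\label{intro:runge}
Assume that the residue field of $\Omega$ has characteristic $0$. Let $Q\subseteq B^\an$ be compact and let $s$ be an analytic section of $\cY^\an\to B^\an$ over a neighborhood of $Q$. Then $s$ is the uniform limit on $Q$ of algebraic sections of $\cY\to B$. These can be chosen to agree with $s$ on any given finite subscheme of $B$ supported in $Q$.
\end{theorem}

Nothing is assumed about the singular fibers of $\cY\to B$ or about the reduction of $B$ and $\cY$.

Over $\mathbb{R}$ and $\mathbb{C}$ the corresponding statement is the tight approximation property of O.\ Benoist and O.\ Wittenberg (cf.\ \cite{BW}). It was established recently by Y.-H.\ Du, B.\ Guo and S.-Y.\ Xie and by P.\ Wu (cf.\ \cite{DGX}, \cite{Wu}), building on work of A.\ Gournay (cf.\ \cite{Go}). These proofs extend $s$ to a $C^\infty$-section and cancel its $\bar\partial$ by inserting many small spheres. Neither step is available over $\Omega$: there are no $C^\infty$-sections, and a sum of small corrections stays small. The interpolation of jets alone is the weak approximation conjecture of B.\ Hassett and Y.\ Tschinkel (cf.\ \cite{HT}, and the introduction of \cite{Wu} for the work of Liu, Cao-Tian and Starr-Tian on it). But jets give no control at the non-classical points of $B^\an$. Theorem \ref{intro:runge} does, and so it allows one to prescribe the reduction of a section along whole components of the special fiber of a model of $B$ (cf.\ Corollary \ref{cor:density}).

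Our starting point was the Fargues-Fontaine curve $X_E$ attached to a finite extension $E$ of $\Q_p$ and an algebraically closed perfectoid field of characteristic $p$. J.\ Ansch\"utz proved that torsors under reductive group schemes over $X_E$ are trivial away from a closed point $x$ (cf.\ \cite{An}), extending a result of L.\ Fargues (cf.\ \cite{Fa}). The last step of his proof modifies a torsor at $x$. It uses that the completion $E(X)_x$ of the function field $E(X)$, which is a period field $B_{\mathrm{dR}}$, is abstractly a field of Laurent series, so that Steinberg's theorem applies to it. To modify a section of a rationally connected fibration at $x$ one needs the following statement instead.

\begin{theorem}[cf.\ Theorem \ref{thm:requiv}]
\label{intro:requiv}
Let $k$ be algebraically closed of characteristic $0$. Any two rational points of a smooth projective rationally connected variety over $k((t))$ are $R$-equivalent.
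\end{theorem}

We derive this from Theorem \ref{intro:runge}. The question was raised by J.-L.\ Colliot-Th\'el\`ene (cf.\ \cite[Section 10]{CT}). It is treated for rationally simply connected varieties in \cite{Pi} and for del Pezzo surfaces of degrees $3$ and $4$ in \cite{Ti1}. The weaker equality $\mathrm{CH}_0=\Z$ is proven in \cite[Corollary 1.4]{HW}, using \cite{Ti2}. For the Fargues-Fontaine curve we then obtain the following.

\begin{theorem}[cf.\ Theorem \ref{thm:ff}]
\label{intro:ff}
Let $Y$ be a smooth projective rationally connected variety over $E(X)$ which has a rational point. For every finite set $S$ of closed points of $X_E$ the map
$$
Y(E(X))\to \prod_{x\in S}Y(E(X)_x)
$$
has dense image.
\end{theorem}

We do not prove that a rational point over $E(X)$ always exists, and we make no claim about Theorem \ref{intro:runge} in positive residue characteristic.

The proof of Theorem \ref{intro:runge} has three steps. In Section \ref{sec:patching} we show that two local sections can be glued at a point of type $3$ as soon as their values there are $R$-equivalent. Patching at such points comes from the work of V.\ Mehmeti on linear groups (cf.\ \cite{Me}, \cite{HHK}), and the link between $R$-equivalence and approximation goes back to M.\ Roth and J.\ Starr (cf.\ \cite{RS}). In Sections \ref{sec:annuli} and \ref{sec:classes} we show that $R$-equivalence classes are constant along discs and annuli. Hence they depend on a bounded number of parameters in the residue field, and they can be specialized. The use of free Galois orbits in this step is inspired by \cite{TZ}. In Section \ref{sec:covers} we realize a given class by a section over a cyclic cover of $B$ and, as in \cite{GHS}, degenerate the cover to a split one. A class will in general change along the way. The main point is that a counterexample with the largest possible number of parameters survives the degeneration.

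\section{Patching}
\label{sec:patching}

All fields have characteristic $0$. A complete field is a field which is complete for a non-trivial non-archimedean absolute value, and analytic spaces are good Berkovich spaces. A rationally connected variety is by definition smooth, projective and geometrically rationally connected. We write $y\sim y'$ if two rational points are $R$-equivalent. Uniform convergence of sections refers to the chordal metric of a projective embedding.

Let $Z\to S$ be smooth and projective with rationally connected fibers. We denote by $N(Z/S)$ the open subscheme of $\mathrm{Hom}_S(\PP^1_S,Z)$ of very free maps $h$, i.e., those with $H^1(\PP^1,h^\ast T_{Z/S}(-2))=0$. It is a disjoint union of quasi-projective $S$-schemes, and
$$
\ev=(\ev_0,\ev_\infty)\colon N(Z/S)\to Z\times_S Z
$$
is smooth. We will constantly use the following theorem of J.\ Koll\'ar (cf.\ \cite{Ko99}, \cite[Theorem 23]{Ko04}), which holds more generally over large fields.

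\begin{theorem}
\label{thm:kollar}
Let $L$ be a henselian non-trivially valued field and let $Y/L$ be rationally connected. Two points $y,y'\in Y(L)$, possibly equal, are $R$-equivalent if and only if $(y,y')$ lifts to an $L$-point of $N(Y/L)$.
\end{theorem}

In particular, $R$-equivalence classes are open in $Y(L)$. If $L_0$ is a dense henselian subfield of a complete field $L$ and $P$ is a smooth $L_0$-scheme, then $P(L_0)$ is dense in $P(L)$. Hence $L_0$-points which are $R$-equivalent over $L$ are $R$-equivalent over $L_0$.

\begin{lemma}
\label{lem:open}
Let $S$ be of finite type over a complete field, let $W\to S^\an$ be a morphism of analytic spaces and let $w\in W$.
\newline
i) If $P\to S$ is smooth, then the values at $w$ of germs of $S^\an$-morphisms $W\to P^\an$ are dense in the set of $\HH(w)$-points of $P$ over $S$.
\newline
ii) Let $Z\to S$ be as above and let $y,y'\colon W\to Z^\an$ be $S^\an$-morphisms with $y(w)\sim y'(w)$ over $\HH(w)$. Then $(y,y')$ lifts to $N(Z/S)^\an$ near $w$. In particular, $y\sim y'$ at all points near $w$.
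\end{lemma}
\begin{proof}
The local ring $\OO_{W,w}$ is henselian and its residue field is a dense henselian subfield of $\HH(w)$ (cf.\ \cite[Section 2]{Be93}). This gives i). Part ii) follows from Theorem \ref{thm:kollar} and i), applied to $\ev$.
\end{proof}

Let $C$ be a smooth projective connected curve over a complete field $L$ and let $Z\to C$ be projective with rationally connected generic fiber. Sections of $Z\to C$ are required to take values in the locus $Z^\sm$ where $Z\to C$ is smooth. Recall that a point of type $3$ of $C^\an$ has exactly two branches.

\begin{proposition}
\label{prop:patching}
Let $\Xi\subseteq C^\an$ be a finite set of points of type $3$. Let $C^\an\setminus\Xi$ be the disjoint union of finitely many open sets $V_j$, such that each $\xi\in\Xi$ lies in the closures of two different $V_j$. Let $s_j$ be an analytic section over a neighborhood of $\overline{V}_j$ and assume that
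$$
s_i(\xi)\sim s_j(\xi)\ \textrm{ over } \HH(\xi)\quad\textrm{for all }\xi\in\Xi\cap \overline{V}_i\cap\overline{V}_j.
$$
Let $Q_j\subseteq V_j$ be compact and let $D\subseteq C$ be a finite subscheme. Then there is a sequence of algebraic sections which, for every $j$, agree with $s_j$ on $D\cap V_j$ and converge to $s_j$ uniformly on $Q_j$.
\end{proposition}
\begin{proof}
By GAGA we may assume that $\Xi$ is non-empty. We also assume that all $V_j$ and $Q_j$ are non-empty.

We first recall how to obtain charts. Let $A$ be an affinoid algebra and let $z$ be a section of a smooth quasi-projective $A$-scheme $P$. Then there is an analytic isomorphism $\exp_z$ over $A$ from a neighborhood of the zero section of $z^\ast T_{P/A}$ onto a neighborhood of $z$, whose derivative along the zero section is the identity. Indeed, let $J\to P$ be a torsor under a vector bundle with $J$ affine (Jouanolou's trick), and lift $z$ to a section $\tilde z$ of $J$, with ideal $I$. A splitting of $I\to I/I^2$ defines a map $J\to \tilde z^\ast T_{J/A}$ which is \'etale along $\tilde z$. We invert it near the zero section, restrict to a splitting of $\tilde z^\ast T_{J/A}\to z^\ast T_{P/A}$ and project to $P$. We write $\log_z$ for the inverse of $\exp_z$.

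For $\xi\in\Xi$ choose a rational function $g=g_\xi$ with $|g(\xi)|\notin|\bar L|$. For $r'<|g(\xi)|<r''$ in $|\bar L^\times|$ let $A_\xi$ be the connected component of $\{r'\leq |g|\leq r''\}$ containing $\xi$. These affinoid domains form a basis of neighborhoods of $\xi$. We take them so small that they are pairwise disjoint, miss $D$ and the $Q_j$, and lie over a dense open $C^\circ\subseteq C$ over which $Z$ is smooth with rationally connected fibers. Put
$$
C'_\xi:=A_\xi\cap\{|g|=r'\},\qquad C''_\xi:=A_\xi\cap\{|g|=r''\}.
$$
For small $A_\xi$ these lie on the two different branches at $\xi$, say $C'_\xi\subseteq V_{i(\xi)}$ and $C''_\xi\subseteq V_{j(\xi)}$. By Lemma \ref{lem:open} we may also assume that there is a section $m_\xi$ of $N:=N(Z_{C^\circ}/C^\circ)$ over $A_\xi$ with
$$
\ev(m_\xi)=(s_{i(\xi)},s_{j(\xi)}).
$$
Let $U_j$ be the complement in $V_j$ of the sets $A_\xi\cap\{r'<|g|<r''\}$, and let $U_j^+$ be the union of $U_j$ and the adjacent $A_\xi$. These are compact analytic domains different from $C^\an$, hence affinoid (cf.\ \cite{FM}). Put $T_j:=s_j^\ast T_{Z/C}$, and fix charts along $s_j$ over $U_j^+$ and along $m_\xi$ over $A_\xi$.

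Consider small elements
$$
v_j\in\Gamma(U_j,T_j(-D)),\quad \mu_\xi\in\Gamma(A_\xi,m_\xi^\ast T_{N/C^\circ}),\quad u'_\xi\in\OO(C'_\xi),\quad u''_\xi\in\OO(C''_\xi).
$$
The section $h_\xi:=\exp_{m_\xi}(\mu_\xi)$ is a family of maps from $\PP^1$ to the fibers of $Z$. We define
$$
\Phi(v,\mu;u):=\Bigl(\log_{s_{i(\xi)}}h_\xi(u'_\xi)-v_{i(\xi)},\ \log_{s_{j(\xi)}}h_\xi(1/u''_\xi)-v_{j(\xi)}\Bigr)_{\xi\in\Xi}
$$
in $\bigoplus_\xi \Gamma(C'_\xi,T_{i(\xi)})\oplus\Gamma(C''_\xi,T_{j(\xi)})$. This is an analytic map between neighborhoods of $0$ in Banach spaces, with $\Phi(0,0;0)=0$. Its derivative in $(v,\mu)$ at the origin is
$$
\Lambda(v,\mu)=\bigl(d\ev_0(\mu_\xi)-v_{i(\xi)},\ d\ev_\infty(\mu_\xi)-v_{j(\xi)}\bigr)_\xi.
$$
As $\ev$ is smooth, $(d\ev_0(\mu_\xi),d\ev_\infty(\mu_\xi))$ is an arbitrary section of $T_{i(\xi)}\oplus T_{j(\xi)}$ over $A_\xi$. Tate's acyclicity theorem for $T_j(-D)$ and the covering of $U_j^+$ by $U_j$ and the adjacent $A_\xi$ thus shows that $\Lambda$ is surjective. By the open mapping theorem and successive approximation, $\Phi(v,\mu;u)=0$ has a solution for every sufficiently small $u$, and it can be chosen to tend to $0$ with $u$.

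For each $\xi$ choose $e\geq 1$ and $c\in L^\times$ with $r'<|c|^{1/e}<r''$, and put
$$
u_\xi:=(g_\xi^e/c)^n,\qquad u'_\xi:=u_\xi|_{C'_\xi},\qquad u''_\xi:=u_\xi^{-1}|_{C''_\xi}.
$$
Then $u'_\xi$ and $u''_\xi$ tend to $0$ for $n\to\infty$. The equation $\Phi=0$ says that the sections $\exp_{s_j}(v_j)$ over $U_j$ and $h_\xi(u_\xi)$ over $A_\xi$ agree on all overlaps. They glue to a section over $C^\an$, which is algebraic by GAGA. Letting $n$ grow gives the required sequence.
\end{proof}

\section{Discs and annuli}
\label{sec:annuli}

\begin{definition}
A complete field $L$ is called cyclic if its residue field is algebraically closed of characteristic $0$ and $|L^\times|=\Gamma\times|t|^{\Z}$ for a non-trivial countable divisible group $\Gamma$ and some $t\in L^\times$.
\end{definition}

In a cyclic field every element of absolute value $1$ has roots of all orders, and $t$ generates $L^\times/L^{\times n}$ for every $n$.

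\begin{lemma}
\label{lem:annulus}
Let $L$ be cyclic and let $Y/L$ be rationally connected.
\newline
i) Let $A=\{r<|T|<R\}$ be an open annulus and let $f\colon A\to Y^\an$ be a morphism. If $a,a'\in A(L)$ and $a'/a$ has roots of all orders in $L$, then $f(a)\sim f(a')$.
\newline
ii) A morphism from an open disc to $Y^\an$ maps all $L$-points into one $R$-equivalence class.
\end{lemma}
\begin{proof}
In ii) we can translate the coordinate so that two given points satisfy $|a-a'|<|a|$, and then i) applies. In i) assume $a\neq a'$ and choose $r_1,r_2\notin|\bar L^\times|$ with
$$
r<r_1<|a|,|a'|<r_2<R.
$$
Let $\eta_i\in A$ be the point $|T|=r_i$. As the residue field is algebraically closed of characteristic $0$, the algebraic closure of $\HH(\eta_i)$ is generated by the roots of $t$ and $T$. Over an algebraically closed field all points of $Y$ are $R$-equivalent. Hence there is an $n$ such that $f(\eta_i)\sim f(a)$ over
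$$
\HH(\eta_i)(t^{1/n},T^{1/n})
$$
for $i=1,2$. Choose an $n$-th power $c\in L$ with $c^n=a'/a$ and consider
$$
\varphi\colon\PP^1_L\to\PP^1_L,\qquad \varphi(w)=a\Bigl(\frac{1+cu}{1+u}\Bigr)^n,\quad\textrm{where } u=w^n/t.
$$
Then $\varphi(0)=a$ and $\varphi(\infty)=a'$. The set $\Xi:=\varphi^{-1}\{\eta_1,\eta_2\}$ is finite and consists of points of type $3$.

Wherever $|1+u|\geq 1$ we have $|1+u|=\max(1,|u|)$ and thus $|\varphi|\leq\max(|a|,|a'|)$. Hence $|1+u|<1$ at the points above $\eta_2$. In the same way $|1+cu|<1$ at the points above $\eta_1$. In both cases it follows that $t$ is an $n$-th power in $\HH(\xi)$ for $\xi\in\Xi$. Then so are $a$ and $T=\varphi(w)$. Therefore $f(\varphi(\xi))\sim f(a)$ over $\HH(\xi)$.

We apply Proposition \ref{prop:patching} to $Z=Y\times\PP^1$ and $D=\{0,\infty\}$, with the map $f\circ\varphi$ on $\{r_1<|\varphi|<r_2\}$ and the constant map $f(a)$ on the rest of the complement of $\Xi$. We get a morphism $\PP^1_L\to Y$ sending $0$ to $f(a)$ and $\infty$ to $f(a')$.
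\end{proof}

\begin{lemma}
\label{lem:immediate}
Let $L$ be cyclic and let $Y/L$ be rationally connected. Let $L'$ be the completion of a finitely generated valued extension of $L$ with the same value group and the same residue field. Then every point of $Y(L')$ is $R$-equivalent to a point of $Y(L)$.
\end{lemma}
\begin{proof}
By induction we may assume that $L'$ is the completion of $L(u)$ with $u\notin L$. Then $L'=\HH(x)$ for the point $x\in\A^{1,\an}_L$ defined by $u$. By assumption, for each $a\in L$ there is an $a'\in L$ with $|u-a'|<|u-a|$. Thus the closed discs
$$
D_a:=\{|T-a|\leq|u-a|\},\qquad a\in L,
$$
are nested, contain $x$, and have no common $L$-point. They have no common point which is algebraic over $L$ either, because the average of its conjugates would be a common $L$-point. So every non-zero polynomial has constant absolute value on some $D_a$, and $\bigcap_a D_a=\{x\}$.

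By Lemma \ref{lem:open} a given point of $Y(L')$ is $R$-equivalent to $f(x)$ for a morphism $f$ to $Y^\an$ defined near $x$. By compactness $f$ is defined on some $D_a$, hence on the open disc $\{|T-a'|<|u-a|\}$. Lemma \ref{lem:annulus} over $L'$ gives $f(u)\sim f(a')$.
\end{proof}

\section{Classes at points of type 3}
\label{sec:classes}

Let $\Omega$, $B$, $\cY$ and $Y$ be as in the introduction. We assume that the residue field $k$ of $\Omega$ has characteristic $0$ and that $|\Omega^\times|$ is countable. As $\cY$ is smooth, all sections of $\cY\to B$, algebraic or analytic, take values in $\cY^\sm$. We fix a lift $k\subseteq\OO_\Omega$ and a non-empty finite set $\Xi\subseteq B^\an$ of points of type $3$.

From now on an \textit{extension of $k$} means an algebraically closed extension of finite transcendence degree. For such an extension $k'$ let $\Omega_{k'}$ resp.\ $H_{\xi,k'}$ be the completion of the fraction field of $k'\otimes_k\Omega$ resp.\ $k'\otimes_k\HH(\xi)$ for the Gauss norm, which is trivial on $k'$. Both fields have residue field $k'$. The field $\Omega_{k'}$ is algebraically closed with value group $|\Omega^\times|$. The field $H_{\xi,k'}$ is cyclic, and it is the completed residue field of the unique point of $B^\an_{\Omega_{k'}}$ above $\xi$.

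\begin{definition}
For an extension $k'$ of $k$ we set
$$
\cR(k'):=\prod_{\xi\in\Xi}Y(H_{\xi,k'})/R.
$$
This is functorial in $k'$. A class in $\cR(k')$ is called algebraic if it is the class of a section of $\cY\to B$ defined over $\Omega_{k'}$. It is called primitive if it does not come from $\cR(k_1)$ for any proper subextension $k_1\subsetneq k'$.
\end{definition}

If $T$ is an integral variety over the residue field of one of these complete fields $L$, then the Gauss point of $T_L^\an$ is the point reducing to the generic point of $T$. Let $T$ run through smooth varieties whose function fields exhaust $k'$. Then the completed residue fields of the Gauss points of $T_\Omega^\an$ resp.\ $T^\an_{\HH(\xi)}$ exhaust a dense henselian subfield of $\Omega_{k'}$ resp.\ $H_{\xi,k'}$. By Section \ref{sec:patching}, every class is thus represented by analytic maps defined near Gauss points for $T$ large enough, and two representatives become $R$-equivalent near the Gauss points after enlarging $T$. The same holds with $k$ replaced by any subextension of $k'$.

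\begin{lemma}
\label{lem:bounded}
If $\cR(k')$ contains a primitive class, then $\trdeg(k'/k)\leq|\Xi|\cdot\dim Y$.
\end{lemma}
\begin{proof}
Fix $\xi\in\Xi$, put $H:=\HH(\xi)$ and let $z\in Y(H_{\xi,k'})$. It suffices to show that the class of $z$ comes from a subextension $k_1$ with $\trdeg(k_1/k)\leq\dim Y$.

Let $L$ be the completion of the relative algebraic closure of $H(z)$ in $H_{\xi,k'}$. Its residue field $k_1\subseteq k'$ is algebraically closed, of transcendence degree at most $\dim Y$ over $k$. A lift of $k_1$ to $\OO_L$ extending the lift of $k$ gives an isometric $H$-embedding
$$
\iota\colon H_{\xi,k_1}\to L\subseteq H_{\xi,k'},
$$
and $L$ has the same value group and residue field as the image. By Lemma \ref{lem:immediate} we have $z\sim\iota(z_1)$ for some $z_1\in Y(H_{\xi,k_1})$.

It remains to compare $\iota$ with the standard embedding $\iota_0$. We may assume that $z_1$ is the value of a morphism $f$ defined near the Gauss point of $T_H^\an$, for a smooth $k$-variety $T$ with $k(T)\subseteq k_1$. The embeddings $\iota$ and $\iota_0$ define two $H_{\xi,k'}$-points of $T$ with the same reduction in $T(k')$. They lie in one residue class, which is an open polydisc over $H_{\xi,k'}$. This polydisc maps to the Gauss point of $T_H^\an$, so $f$ is defined on all of it. Lemma \ref{lem:annulus} gives $\iota(z_1)\sim\iota_0(z_1)$.
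\end{proof}

Next we specialize classes. Let $k'\subseteq\ell$ be extensions of $k$ with $\trdeg(\ell/k')=1$, and let $v$ be a non-trivial valuation of $\ell$ which is trivial on $k'$. Then $\ell$ is the union of the function fields of smooth projective curves $T/k'$, and $v$ gives a point $p\in T(k')$ on each of them. Let $\gamma$ resp.\ $\gamma_\xi$ be the Gauss point of $T$ over $\Omega_{k'}$ resp.\ $H_{\xi,k'}$. If $\sigma$ is a local parameter at $p$, every neighborhood of $\gamma$ resp.\ $\gamma_\xi$ contains an annulus $\{r<|\sigma|<1\}$ in the residue disc of $p$. By a \textit{nearby point} we mean an $\Omega_{k'}$-point $w$ of such an annulus, with $r$ sufficiently close to $1$.

Represent $c\in\cR(\ell)$ by morphisms $z_\xi$ defined near the points $\gamma_\xi$, and set
$$
\spe(c):=\bigl([z_\xi(w)]\bigr)_{\xi\in\Xi}\in\cR(k')
$$
for a nearby point $w$. This does not depend on $w$ by Lemma \ref{lem:annulus}, because $\Omega_{k'}$ is algebraically closed. It is unchanged if $T$ is enlarged, and it does not depend on the $z_\xi$ by Lemma \ref{lem:open}.

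\begin{lemma}
\label{lem:sp}
The map $\spe=\spe_{v,k'}\colon\cR(\ell)\to\cR(k')$ has the following properties.
\newline
i) It is a left inverse of $\cR(k')\to\cR(\ell)$.
\newline
ii) It sends algebraic classes to algebraic classes.
\newline
iii) Let $\ell_1\subseteq\ell$ be a subextension such that $k_1:=k'\cap\ell_1$ maps onto the residue field of $v|_{\ell_1}$. Then $\spe$ maps the image of $\cR(\ell_1)$ into the image of $\cR(k_1)$.
\end{lemma}
\begin{proof}
i) Take the $z_\xi$ constant.

ii) A section over $\Omega_\ell$ is a point of the scheme of sections over $\Omega_{k'}$, and it lies in the smooth locus of its Zariski closure. By Lemma \ref{lem:open} we can approximate it by the value at $\gamma$ of an analytic family of sections $s$ defined near $\gamma$, for $T$ large. This does not change its class, as $R$-equivalence classes are open. We may take for $z_\xi$ the evaluation of $s$ at $\xi$. Then the specialized class is that of the section $s(w)$.

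iii) If $v$ is trivial on $\ell_1$, then $\ell_1=k_1$ and we use i). Otherwise $\trdeg(\ell_1/k_1)=1$, since $\trdeg(k'/k_1)\leq\trdeg(\ell/\ell_1)$. A class in $\cR(\ell_1)$ is represented by morphisms $z_\xi$ near the Gauss points of a curve $T_1/k_1$. They are defined on the base changes of an annulus $A_1$ over $\Omega_{k_1}$ in the residue disc of the center of $v$. For $T$ large there is a finite map $\pi\colon T\to T_1\otimes_{k_1}k'$, and it sends nearby points $w$ into $A_1(\Omega_{k'})$. By Lemma \ref{lem:annulus} we have $z_\xi(\pi(w))\sim z_\xi(w_1)$ for any $w_1\in A_1(\Omega_{k_1})$.
\end{proof}

By i), ii) and induction on the transcendence degree, a class is algebraic if and only if its image over any given larger extension is algebraic.

\section{Degeneration of covers}
\label{sec:covers}

We keep the assumptions of Section \ref{sec:classes}. The following statement is the heart of Theorem \ref{intro:runge}.

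\begin{theorem}
\label{thm:classes}
Every class in $\cR(k)$ is algebraic.
\end{theorem}

We first attach a family to an arbitrary class $c\in\cR(k_0)$ over an extension $k_0$ of $k$. Let $n\geq 1$, let $\Delta$ be an effective divisor on $B$ and let $b\in H^0(B,\OO(n\Delta))$ be a non-constant function with $|b-1|<1$ at all $\xi\in\Xi$. Let $\cC\to B\times\A^1$ be the finite flat cover defined in the total space of $\OO(\Delta)$ by
$$
z^n=1+\lambda(b-1),\qquad\lambda\in\A^1.
$$
All its fibers $C_\lambda$ are geometrically reduced, and $C_0$ is a union of $n$ copies of $B$. For $|\lambda|\leq 1$ the binomial series for $(1+\lambda(b-1))^{1/n}$ converges at $\xi$. It defines a point $p_\xi(\lambda)$ of $C_\lambda$ above $\xi$, which depends analytically on $\lambda$. Thus if $\lambda\in\OO_{\Omega_{k'}}$, every rational $B$-map $f\colon C_\lambda\dashrightarrow\cY$ over $\Omega_{k'}$ has a class
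$$
\cl(f):=\bigl([f(p_\xi(\lambda))]\bigr)_{\xi\in\Xi}\in\cR(k').
$$
For $\lambda=0$ this class is algebraic, as all $p_\xi(0)$ lie on the component $z=1$.

\begin{lemma}
\label{lem:cover}
One can choose $n$, $\Delta$ and $b$ over $\Omega$ such that $C_1$ is smooth and connected and there is a $B$-morphism $f\colon C_1\to\cY^\sm$ over $\Omega_{k_0}$ with
$$
\cl(f)=c,\qquad H^1(C_1,f^\ast T_{\cY/B})=0.
$$
\end{lemma}
\begin{proof}
By Lemma \ref{lem:open} there are disjoint open annuli $A_\xi\subseteq B^\an$ around the points $\xi$, with coordinates $t_\xi$, and sections $z_\xi$ over their base changes to $\Omega_{k_0}$ which represent $c$. Choose points $\xi^-,\xi^+$ of type $3$ on the skeleton of $A_\xi$, one on each side of $\xi$. Let $s_0$ be a section of $\cY\to B$ (cf.\ \cite{GHS}). For a sufficiently divisible $n$ the values of $z_\xi$ and $s_0$ at $\xi^\pm$ become $R$-equivalent over $H_{\xi^\pm,k_0}(t_\xi^{1/n})$, for all $\xi$.

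By the approximation theorem for independent absolute values there is a function $b\in\Omega(B)$ with $|b-1|<1$ at each $\xi$ and $|b/t_\xi-1|<1$ at each $\xi^\pm$. Choose $\Delta$ very ample with $b\in H^0(B,\OO(n\Delta))$. After a small perturbation $b$ has only simple zeros as a section of $\OO(n\Delta)$. Then $C_1$ is smooth and connected, and $t_\xi$ is an $n$-th power at the points of $C_1^\an$ above $\xi^\pm$.

Apply Proposition \ref{prop:patching} over $\Omega_{k_0}$ to $\cY\times_BC_1\to C_1$ and these points. We use $z_\xi$ above the annulus between $\xi^-$ and $\xi^+$, and $s_0$ elsewhere. We obtain a $B$-morphism $f\colon C_1\to\cY^\sm$ which is as close as we like to $z_\xi$ at $p_\xi(1)$, and hence has class $c$.

Finally, after attaching sufficiently many very free curves in general fibers, $f$ has a smoothing over a pointed curve whose general member is a $B$-morphism $C_1\to\cY^\sm$ with $H^1=0$ (cf.\ \cite[II.7.9, II.7.10, IV.6]{Ko96}, \cite{HT}). The points $p_\xi(1)$ lie over the generic point of $C_1$, hence away from the attached curves. So the members of the smoothing close to the comb still have class $c$.
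\end{proof}

By the vanishing of $H^1$, the scheme of $B$-morphisms $C_\lambda\to\cY^\sm$ is smooth over $\A^1$ at $f$. It is open in the Hilbert scheme of $\cC\times_B\cY$ over $\A^1$. Let $M$ be the closure of the irreducible component containing $f$, with its reduced structure. It is an integral $\Omega$-scheme, projective and surjective over $\A^1$. Let $\Gamma\subseteq\cC_M\times_B\cY$ be the universal subscheme.

\begin{lemma}
\label{lem:graph}
The projection $\Gamma\to\cC_M$ is an isomorphism over an open set which contains the generic points of all fibers of $\cC_M\to M$.
\end{lemma}
\begin{proof}
Let $m\in M$. Choose a discrete valuation ring $R$ and a map $\Spec(R)\to M$ sending the closed point to $m$ and the generic point to the generic point. By flatness $\Gamma_R$ is the closure of its generic fiber, which is a graph. At a generic point $\beta$ of its reduced special fiber the local ring of $\cC_R$ is a discrete valuation ring. As $\cY\to B$ is proper, $\Gamma_R\to\cC_R$ is an isomorphism near $\beta$. We conclude by the fiberwise criterion for isomorphisms.
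\end{proof}

Every $\Omega_{k'}$-point $m$ of $M$ with $|\lambda(m)|\leq 1$ therefore gives a rational map $f_m$ and a class $\cl(m):=\cl(f_m)$.

We now use the following theorem of K.\ Adiprasito, G.\ Liu, I.\ Pak and M.\ Temkin (cf.\ \cite{ALPT}): an integral flat projective $\OO_\Omega$-scheme has an alteration which is polystable with smooth generic fiber. This means that it is \'etale locally isomorphic to a product of schemes
$$
\Spec\bigl(\OO_\Omega[x_0,\ldots,x_j]/(x_0\cdots x_j-a)\bigr),\qquad 0\neq a\in\OO_\Omega.
$$
We apply it to the closure of $M$ in some $\PP^N\times\PP^1$ over $\OO_\Omega$ and restrict to $\A^1_{\OO_\Omega}$. We get an integral polystable $\OO_\Omega$-scheme $\cM$, proper over $\A^1_{\OO_\Omega}$, whose generic fiber is smooth and surjects onto $M$.

\begin{lemma}
\label{lem:reduction}
i) The class of a point $m\in\cM(\OO_{\Omega_{k'}})$ depends only on its reduction. This defines maps $\cl\colon\cM(k')\to\cR(k')$, functorial in $k'$.
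\newline
ii) Let $k'\subseteq\ell$ and $v$ be as in Lemma \ref{lem:sp}. If $\mu\in\cM(\ell)$ specializes under $v$ to $\bar\mu\in\cM(k')$, then
$$
\spe(\cl(\mu))=\cl(\bar\mu).
$$
\end{lemma}
\begin{proof}
i) The formal fiber of a point of $\cM(k')$ is a non-empty product of open discs and of domains
$$
\{|x_1|,\ldots,|x_j|<1,\ |x_1\cdots x_j|>|a|\}
$$
(cf.\ \cite[Lemma 4.4]{Be99}). These domains are logarithmically convex. Changing one coordinate at a time, we can thus join any two $\Omega_{k'}$-points of the formal fiber by a chain of open discs and annuli. Let $A$ be one of them. Pulling back $\Gamma$ along $p_\xi$ gives a closed analytic subspace of $A\times Y^\an$ over $H_{\xi,k'}$. By Lemma \ref{lem:graph} it is a graph outside a discrete subset of $A$ which contains no $\Omega_{k'}$-point. As $Y$ is projective and $A$ is a smooth curve, we get a morphism $A\to Y^\an$ over $H_{\xi,k'}$ whose value at $m\in A(\Omega_{k'})$ is $f_m(p_\xi(\lambda(m)))$. Now apply Lemma \ref{lem:annulus}.

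ii) We use the notation from the definition of $\spe$. By Lemma \ref{lem:open}, for $T$ large there is a morphism $m$ from a neighborhood of $\gamma$ to the analytified generic fiber of $\cM$ such that $m(\gamma)$ reduces to $\mu$. By Lemma \ref{lem:graph} the map $f_m(p_\xi(\lambda(m)))$ is analytic near $\gamma_\xi$, and these maps represent $\cl(\mu)$. Hence $\spe(\cl(\mu))=\cl(m(w))$ for nearby points $w$.

Let $h$ be one of finitely many generators of the coordinate ring of an affine neighborhood of $\bar\mu$ in $\cM$. The function $\tilde h:=h(\mu)\in k'(T)$ is regular at $p$ with value $h(\bar\mu)$. We have $|m^\ast h-\tilde h|<1$ at $\gamma$, hence at nearby points. Thus $|h(m(w))-h(\bar\mu)|<1$, i.e., $m(w)$ reduces to $\bar\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
Assume that there is a non-algebraic class in $\cR(k)$. It is primitive. By Lemma \ref{lem:bounded} there is a largest integer $d$ for which some extension $k_0$ of transcendence degree $d$ carries a primitive non-algebraic class $c$. We carry out the above construction for $c$.

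The morphism $\cM\to\A^1_{\OO_\Omega}$ is flat over $\A^1_\Omega$. By \cite[Th\'eor\`eme 5.2.2]{RG} there is a blow-up $\cS\to\A^1_{\OO_\Omega}$, with center in the special fiber, such that the strict transform $\cM'$ of $\cM$ is flat, proper and of finite presentation over $\cS$. The special fiber $\cS_k$ is a curve, and it is connected by Zariski's connectedness theorem. We pull back $\cl$ to $\cM'$. Call a point $e\in\cS(k)$ \textit{bad} if there are an extension $k'$ of transcendence degree $d$ and a point of $\cM'(k')$ above $e$ whose class is primitive and non-algebraic.

Let $e_1,e_0\in\cS(k)$ be the reductions of the points $\lambda=1$ and $\lambda=0$. The map $f$ of Lemma \ref{lem:cover} lifts to a point of $\cM'(\OO_{\Omega_{k_0}})$, whose reduction lies above $e_1$ and has class $c$. So $e_1$ is bad. The fiber of $\cM'$ over the $\OO_\Omega$-point $\lambda=0$ of $\cS$ is flat over $\OO_\Omega$. Hence every $k'$-point above $e_0$ lifts to an $\OO_{\Omega_{k'}}$-point with $\lambda=0$, and its class is algebraic. So $e_0$ is not bad. As $\cS_k$ is connected, we get a contradiction from the following claim: \textit{if an irreducible component $S$ of $\cS_k$ contains a bad point $e$, then every $e'\in S(k)$ is bad.}

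Let $\bar\mu\in\cM'(k')$ be a point showing that $e$ is bad. By flatness there is an irreducible curve over $k'$ in $\cM'_{k'}$ which passes through $\bar\mu$ and dominates $S_{k'}$. Let $\ell$ be an algebraic closure of its function field, so that $\trdeg(\ell/k)=d+1$. Its generic point $\mu\in\cM'(\ell)$ specializes to $\bar\mu$ under a valuation $v$ of $\ell$ with residue field $k'$. Note that $v$ is non-trivial on $k(S)\subseteq\ell$.

By Lemmas \ref{lem:sp} and \ref{lem:reduction} the class $\cl(\mu)$ is not algebraic. It comes from a primitive class $c_1\in\cR(\ell_1)$ for some subextension $\ell_1\subseteq\ell$, and $c_1$ is not algebraic either. By the maximality of $d$,
$$
\trdeg(\ell_1/k)\leq d.
$$
Let $\kappa_1\subseteq k'$ be the residue field of $v|_{\ell_1}$. Lifting transcendence bases, we find subextensions $k_1\subseteq\ell_1$ and $k''\subseteq\ell$ with $k_1\subseteq k''$, on which $v$ is trivial and which map isomorphically onto $\kappa_1$ resp.\ $k'$. We apply Lemmas \ref{lem:sp} and \ref{lem:reduction} to $\spe_{v,k''}$, and see that $\cl(\bar\mu)$ comes from $\cR(\kappa_1)$. But $\cl(\bar\mu)$ is primitive, so $\kappa_1=k'$. A non-trivial valuation lowers the transcendence degree of the residue field. Therefore $v$ is trivial on $\ell_1$, and $\trdeg(\ell_1/k)=d$.

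It follows that $k(S)$ is not contained in $\ell_1$. Hence $\ell$ is an algebraic closure of the function field of $S_{\ell_1}$, and there is a valuation $v'$ of $\ell$ which is trivial on $\ell_1$ and has center $e'$ on $S$. By properness $\mu$ specializes under $v'$ to a point $\bar\mu'\in\cM'(\ell_1)$ above $e'$. Once more by Lemmas \ref{lem:sp} and \ref{lem:reduction},
$$
\cl(\bar\mu')=\spe_{v',\ell_1}(\cl(\mu))=c_1.
$$
Thus $e'$ is bad, which proves the claim.
\end{proof}

We now drop the assumption that $|\Omega^\times|$ is countable.

\begin{theorem}
\label{thm:runge}
Let $\Omega$ be an algebraically closed complete field of residue characteristic $0$ and let $\cY\to B$ be as in the introduction. Let $s$ be an analytic section over a neighborhood of a compact set $Q\subseteq B^\an$, and let $D\subseteq B$ be a finite subscheme supported in $Q$. Then there are algebraic sections which agree with $s$ on $D$ and converge to $s$ uniformly on $Q$.
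\end{theorem}
\begin{proof}
If $Q=B^\an$ this is GAGA, and if $Q$ is empty it is \cite{GHS}. Otherwise we may enlarge $Q$ to a strictly affinoid domain contained in the interior of a second one, on which $s$ is defined. These data involve only countably many elements of $\Omega$. They descend to a complete algebraically closed subfield with countable value group, and we may replace $\Omega$ by it.

The open sets whose boundary is a finite set of points of type $3$ then form a basis of the topology of $B^\an$. Taking the interior of the closure of a finite union of them, we find an open $V\supseteq Q$ such that $s$ is defined near $\overline V$, and such that $V$ and $B^\an\setminus\overline V$ have the same boundary $\Xi$, a non-empty finite set of points of type $3$. By Theorem \ref{thm:classes} there is an algebraic section $s_1$ with $s_1(\xi)\sim s(\xi)$ for all $\xi\in\Xi$. Apply Proposition \ref{prop:patching} to $s$ on $V$ and $s_1$ on $B^\an\setminus\overline V$.
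\end{proof}

\section{Applications}
\label{sec:applications}

\begin{corollary}
\label{cor:density}
Let $\Omega$ be as in Theorem \ref{thm:runge}, with residue field $k$.
\newline
i) If $Y$ is rationally connected over $\Omega(B)$ and $x_1,\ldots,x_r\in B^\an$ are distinct points of type $2$, $3$ or $4$, then $Y(\Omega(B))$ is dense in $\prod_iY(\HH(x_i))$.
\newline
ii) Let $\mathcal{Z}$ be a flat projective $\OO_\Omega$-scheme with rationally connected generic fiber. Every rational map from $\PP^1_k$ to the smooth locus of $\mathcal{Z}_k$ is the reduction at the Gauss point of a morphism $\PP^1_\Omega\to\mathcal{Z}_\Omega$.
\end{corollary}
\begin{proof}
For i) choose a smooth projective model $\cY$ of $Y$, and combine Lemma \ref{lem:open} with Theorem \ref{thm:runge}. In ii) Hensel's lemma lifts the rational map to a point of $\mathcal{Z}$ with values in the valuation ring of the completed residue field at the Gauss point. By i) we can approximate this point.
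\end{proof}

To pass to fields of Laurent series we need to replace a variety by one which is defined over a curve.

\begin{lemma}
\label{lem:family}
Let $K=k((t))$, let $S$ be a separated $K$-scheme of finite type and let $Z\to S$ be smooth and projective with rationally connected fibers. Let $y_0,y_1$ be sections and let $s_0\in S(K)$. Then $s_0$ has a neighborhood $U\subseteq S(K)$ with the following property: if $y_0(s)\sim y_1(s)$ in $Z_s$ for some $s\in U$, then $y_0(s_0)\sim y_1(s_0)$ in $Z_{s_0}$.
\end{lemma}
\begin{proof}
Put $Y:=Z_{s_0}$. For $y\in Y^\an$ the henselian local ring $\OO_{Z^\an,y}$ surjects onto $\OO_{Y^\an,y}$. As $Y$ is smooth, there is a morphism from a neighborhood of $y$ in $Z^\an$ to $Y^\an$ which restricts to the identity on $Y^\an$. Choose finitely many such retractions $\rho_i$, defined near compact sets $W_i\subseteq Z^\an$ whose interiors cover $Y^\an$.

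By Lemma \ref{lem:open} the points of $W_i\cap W_j$ at which $\rho_i$ and $\rho_j$ are not $R$-equivalent form a closed set, and this set misses $Y^\an$. The map $Z^\an\to S^\an$ is closed. Hence for $s$ near $s_0$ the fiber $Z_s^\an$ misses all these sets and is covered by the interiors of the $W_i$. For $s$ near $s_0$ we also have $\rho_i(y_a(s))\sim y_a(s_0)$ for $a=0,1$ and one, hence every, $i$ with $y_a(s)\in W_i$.

Let $h\colon\PP^1_K\to Z_s$ send $0$ to $y_0(s)$ and $\infty$ to $y_1(s)$. Choose a finite set of points of type $3$ in $\PP^{1,\an}_K$ such that $h$ maps the closure of each component of the complement into the interior of some $W_i$. Proposition \ref{prop:patching}, applied to the maps $\rho_i\circ h$ and $D=\{0,\infty\}$, finishes the proof.
\end{proof}

\begin{theorem}
\label{thm:requiv}
Let $k$ be algebraically closed of characteristic $0$ and let $Y$ be rationally connected over $K=k((t))$. Any two points $y_0,y_1\in Y(K)$ are $R$-equivalent.
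\end{theorem}
\begin{proof}
Let $K^h$ be the algebraic closure of $k(t)$ in $K$. The triple $(Y,y_0,y_1)$ is the fiber at a $K$-point of a family over a smooth $K^h$-variety $S$, and $S(K^h)$ is dense in $S(K)$. By Lemma \ref{lem:family} we may thus assume that it comes from a fibration $\cY\to B$ over $k$ with two sections $y_0,y_1$, where $\cY$ is smooth and projective and $t$ is a local parameter at a point of $B$.

Let $\Omega$ be the completed algebraic closure of $k((\sigma))$. Choose irrational numbers $0<\alpha_0<\alpha_1$, and let $\xi_i\in B^\an_\Omega$ be the point $|t|=|\sigma|^{\alpha_i}$ in the residue disc of the given point of $B$. By Corollary \ref{cor:density} there is a section $x$ over $\Omega$ with
$$
x(\xi_i)\sim y_i(\xi_i),\qquad i=0,1.
$$
By density we may assume that $x$ is defined over $k((\sigma^{1/m}))$ for some $m$, and that the two equivalences hold over the completions of $k(\sigma^{1/m},t)$ at the $\xi_i$. Renaming $\sigma^{1/m}$ and rescaling the $\alpha_i$, we may take $m=1$.

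Now we exchange the roles of $\sigma$ and $t$. The section $x$ gives a point of $Y$ with values in $\Frac(k[[\sigma,t]])$. It extends over the Dedekind ring $k[[\sigma,t]][1/t]$, and so it defines a $K$-analytic map from the open disc $\{|\sigma|<1\}$ to $Y^\an$. Let $\eta_i$ be the point $|\sigma|=|t|^{1/\alpha_i}$ of this disc. Up to rescaling the absolute value, $\HH(\eta_i)$ is the completion of $k(\sigma,t)$ at $\xi_i$. Hence $x(\eta_i)\sim y_i$ over $\HH(\eta_i)$. We apply Proposition \ref{prop:patching} on $\PP^1_K$, with $D=\{0,\infty\}$, to the constant map $y_0$ inside $\eta_0$, the map $x$ between $\eta_0$ and $\eta_1$, and the constant map $y_1$ outside $\eta_1$. This gives a morphism $\PP^1_K\to Y$ sending $0$ to $y_0$ and $\infty$ to $y_1$.
\end{proof}

\section{Weak approximation over the Fargues-Fontaine curve}
\label{sec:ff}

Let $E/\Q_p$ be finite, let $X=X_E$ be as in the introduction and let $X^\ad$ be the adic Fargues-Fontaine curve. We use the following facts (cf.\ \cite{FF}, \cite[Chapter II]{FS}, \cite{KL}).
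\newline
i) The scheme $X$ is noetherian, regular and of dimension $1$. The residue field $C_x$ of a closed point $x$ is algebraically closed of characteristic $0$, the complement of $x$ is affine, and the difference of two closed points is a principal divisor.
\newline
ii) The space $X^\ad$ is quasi-compact, quasi-separated and covered by the adic spectra of sheafy Banach algebras over $E$. There is a morphism of locally ringed spaces $X^\ad\to X$. Each closed point $x$ has a single preimage, whose local ring is henselian with the same completion as $\OO_{X,x}$.
\newline
iii) Pullback along this morphism is an equivalence on vector bundles and preserves their cohomology. For a vector bundle $\mathcal{E}$ and a closed point $x$ one has $H^1(X,\mathcal{E}(nx))=0$ for $n\gg 0$.

\begin{theorem}
\label{thm:ff}
Let $Y$ be a rationally connected variety over $E(X)$ with $Y(E(X))\neq\emptyset$, and let $S$ be a finite set of closed points of $X$. Then $Y(E(X))$ is dense in $\prod_{x\in S}Y(E(X)_x)$.
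\end{theorem}
\begin{proof}
Let $S\neq\emptyset$ and $s\in Y(E(X))$. It suffices to approximate points $y_x$ with values in the dense henselian subfields $\Frac(\OO^h_{X,x})\subseteq E(X)_x$. By N\'eron's smoothening process (cf.\ \cite[Section 3.1]{BLR}) there is a projective model $\cY\to X$ of $Y$ such that $s$ and the $y_x$ extend to sections of $\cY^\sm$ over $X$ resp.\ $\OO^h_{X,x}$. Given $r\geq 1$, we look for a section which agrees with $y_x$ to order $r$ at each $x\in S$.

By Cohen's structure theorem $E(X)_x\cong C_x((t))$. By Theorem \ref{thm:requiv} we have $y_x\sim s$ over $E(X)_x$, and hence over $\Frac(\OO^h_{X,x})$. Let $m_x$ be a very free curve over the latter field with $\ev(m_x)=(y_x,s)$.

Choose $g_x\in E(X)$ whose only zero is a simple zero at $x$. The quasi-compact open sets $\{|g_x|\leq|p|^j\}\subseteq X^\ad$ have intersection $\{x\}$. So they form a basis of neighborhoods of $x$, and they are affinoid for large $j$. For $j$ large the sets
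$$
\Delta_x:=\{|g_x|\leq|p|^j\}
$$
are pairwise disjoint, and by ii) the points $y_x$ resp.\ $m_x$ are defined over $\OO(\Delta_x)$ resp.\ $\OO(\Delta_x)[1/g_x]$. We cover $X^\ad$ by the quasi-compact open sets
$$
U_x:=\{|g_x|\leq|p|^{j+2}\},\quad A_x:=\{|p|^{j+2}\leq|g_x|\leq|p|^j\},\quad U:=\bigcap_{x\in S}\{|g_x|\geq|p|^j\}.
$$
Now we repeat the proof of Proposition \ref{prop:patching} with $y_x$ on $U_x$, with $m_x$ on $A_x$, with $s$ on $U$, with $D=r\sum_{x\in S}[x]$, and with
$$
u_x:=(g_x/p^{j+1})^n.
$$
Sections of vector bundles over these open sets form Banach spaces over $E$. The construction of the charts applies over $\OO(\Delta_x)$ and $\OO(A_x)$. For $s$ we carry out its algebraic part over the affine scheme $X\setminus S$; the resulting power series converge near the zero section over the quasi-compact set $U\cup\bigcup_xA_x$.

It remains to check that $\Lambda$ is surjective. On the inner circles $U_x\cap A_x$ this is Tate's acyclicity on $\Delta_x$. For the outer circles $U\cap A_x=U\cap\Delta_x$ put $T:=s^\ast T_{\cY/X}$. By iii) we have $H^1(X^\ad,T(eD))=0$ for large $e$. The Mayer-Vietoris sequence for $U$ and $\coprod_x\Delta_x$ shows that
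$$
\Gamma(U,T)\oplus\bigoplus_{x\in S}\Gamma(\Delta_x,T(eD))\to\bigoplus_{x\in S}\Gamma(U\cap A_x,T)
$$
is surjective. A section of $T(eD)$ over $\Delta_x$ restricts to a section of $T$ over $A_x$, so $\Lambda$ is surjective.

We obtain a morphism $X^\ad\to\cY$ over $X$ which agrees with $y_x$ to order $r$ at each $x\in S$. In a projective embedding of $\cY$ it is given by a line bundle with generating sections. By iii) it comes from a section of $\cY\to X$.
\end{proof}

\end{document}
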